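# Clusters, Roots of unity and Irreducibility

Claude

*Autonomous unpublished manuscript*

**Abstract.** A cluster integrable system whose Newton polygon has $g$ interior points becomes a nonlinear $q$-difference equation of order $2g$ when the product of its face variables is set equal to $q$. We compute the Galois pseudogroup of this equation for every polygon, every discrete flow of infinite order, every $q$ which is not a root of unity, and all non-resonant Casimirs. It is as large as the Poisson bracket permits. Consequently a generic solution is a new transcendent in the sense of Painlevé: it cannot be obtained from linear equations, abelian functions or equations of lower order, and it satisfies no algebraic differential equation. All algebraic relations among generic solutions come from Bäcklund transformations between pairs. For relativistic Toda chains and for pentagram maps of odd period no condition on the Casimirs is needed.

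## 1 Introduction

The discrete flows of cluster integrable systems are solved by theta functions. If the product of the cluster variables is changed from $1$ to $q$, the same formulas define nonlinear $q$-difference equations. These include most of the $q$-Painlevé equations and their analogues of every even order. Our aim is to show, for all Newton polygons at once, that these equations define new functions. The proof uses the fact that modulo a prime they become integrable again.

### 1.1 Non-autonomous cluster systems

A. Goncharov and R. Kenyon [GK] attached an integrable system to every convex lattice polygon $\Delta$. V. Fock and A. Marshakov [FM] realised it on a double Bruhat cell of a loop group and introduced its group $\mathcal G_\Delta$ of discrete flows. This group was computed in [GI], and it acts by translations on the Jacobians of the spectral curves [F].

The flows also act on the cells of the coextended loop group, where the product $q$ of the face variables is arbitrary. There they multiply the Casimirs by powers of $q$, so that a Casimir becomes a time variable $t$. M. Bershtein, P. Gavrylenko and A. Marshakov [BGM1, BGM2] proposed the resulting equations as the higher analogues of the $q$-Painlevé equations, with solutions given by topological string partition functions; see also [HI].

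### 1.2 The irreducibility problem

Painlevé asked for a proof that his transcendents do not reduce to known functions. For his first equation this was given by K. Nishioka [N1] and H. Umemura [U]. A finer invariant is Malgrange's Galois pseudogroup [M], formed by the local transformations which preserve all rational differential invariants of the equation. For the same equation it was computed by G. Casale [C].

For discrete Painlevé equations the results known to us concern order two. S. Nishioka [N2] proved irreducibility of some $q$-Painlevé equations. G. Casale and D. Davy [CD] found the pseudogroups for general parameters by confluence to differential equations.

We treat all orders. Suppose that $q$ is not a root of unity and that the Casimirs are non-resonant in the explicit sense of sect. 2.2. Theorem 1 says that **the Galois pseudogroup consists of all transformations preserving the Poisson bracket and $dt/t$.** Call a solution *generic* if its $2g$ coordinates are algebraically independent over $\mathbb C(t)$. Theorem 2 draws three conclusions.

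* Over any difference field, a generic solution is either algebraic, or its coordinates and all their derivatives are algebraically independent.
* A generic solution cannot be reached by solving successively linear equations, equations on abelian varieties and arbitrary equations of order less than $2g$.
* Generic solutions, possibly for different polygons, are algebraically independent together with their derivatives, unless two of them are related by a Bäcklund transformation.

We do not treat resonant Casimirs, and we do not classify the non-generic solutions.

### 1.3 From roots of unity to arbitrary $q$

Modulo a prime, $q$ has a large finite order $N$. In sect. 4 we show that the $N$-th power of the flow is then a translation on a family of Jacobians. The determinant of the spectral sheaf maps the system to an autonomous one. Using this map and a combinatorial lemma from sect. 3, we show that the leading exponents of an invariant tensor are divisible by $N$.

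A tensor coming from characteristic zero has bounded exponents, so it is constant in logarithmic cluster coordinates (sect. 5). The poles of the flow then force it to be invariant under the whole symplectic group (sect. 6). Sect. 7 contains the consequences for solutions, and sect. 8 the examples.

Reduction to roots of unity is the method of L. Di Vizio [DV] for linear equations. Integrals of a $q$-Painlevé equation at roots of unity were constructed in [JR]. Our spectral transform is a twisted version of that of [KO, F, GGK]. The use of variational equations follows [CR], and the jet argument of sect. 7 is in the spirit of [PZ].

## 2 Discrete flows for arbitrary $q$

### 2.1 The Dirac operator over the quantum torus

Let $\Delta$ have $g\ge1$ interior lattice points, and let $\Gamma$ be a minimal bipartite graph on a torus $\Sigma$ with Newton polygon $\Delta$ [GK]. The classes $[\alpha]\in H_1(\Sigma)=\mathbb Z^2$ of the zig-zag paths $\alpha$ are the primitive boundary segments of $\Delta$. Gluing discs to the zig-zags gives the dual surface $\tilde\Sigma$, of genus $g$. Put $\Lambda=H_1(\tilde\Sigma,\mathbb Z)$ and $V=H^1(\tilde\Sigma,\mathbb C)$.

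The torus $Y=H^1(\Gamma,\mathbb C^\times)$ of edge weights modulo gauge has the bracket
$$\{A(\gamma),A(\gamma')\}=\langle\gamma,\gamma'\rangle_{\tilde\Sigma}\,A(\gamma)A(\gamma').$$
Its Casimirs are $z_\alpha=A(\alpha)$, subject to $\prod z_\alpha=1$. Its symplectic leaves are torsors under the torus with character lattice $\Lambda$.

Let $\mathbb T_q$ be the algebra generated by $\lambda^{\pm1},\mu^{\pm1}$ with $\mu\lambda=q\lambda\mu$, and write $U^m=\lambda^{m_1}\mu^{m_2}$. Choose a cochain $m(e)\in\mathbb Z^2$ representing the map $H_1(\Gamma)\to H_1(\Sigma)$. Absorbing the Kasteleyn signs into the weights, set
$$\mathfrak D_{bw}=\sum_{e=bw}A_eU^{m(e)}.$$
Let $M_A$ be the left $\mathbb T_q$-module with generators $\psi_w$ and relations $\sum_w\mathfrak D_{bw}\psi_w=0$. As a vector space it is the cokernel of an ordinary Dirac operator on the universal cover of $\Gamma$. The face weights there are periodic, and their product over a period is $q^{\pm1}$. Thus $Y$ is a $(\mathbb C^\times)^2$-bundle over the non-autonomous cluster chart.

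### 2.2 Flows and resonances

Spider moves and contractions of two-valent vertices are Gaussian eliminations in the relations of $M_A$. They act on weights by the usual Poisson birational maps [GK]. An isotopy changes $m(e)$ by a coboundary and multiplies the weights by powers of $q$. After replacing an element of $\mathcal G_\Delta$ by a power, we therefore get a Poisson birational map $\tau$ of $Y$, defined over $\mathbb Z[q^{\pm1}]$, with
$$M_{\tau A}\simeq M_A,\qquad \tau^*z_\alpha=q^{n_\alpha}z_\alpha .$$
The integer $n_\alpha$ is the displacement of the zig-zag $\alpha$. By [GI], the flow has infinite order exactly when
$$n_\alpha\ \text{ is not a linear function of }\ [\alpha]. \tag{1}$$
We always assume (1).

Fix numbers $c_\alpha$ with product $1$ and put
$$X=\{(A,t)\in Y\times\mathbb C^\times:\ z_\alpha(A)=c_\alpha t^{n_\alpha}\}.$$
This is a torus with coordinates $t,x_1,\dots,x_{2g}$. We write $x^u$, $u\in\Lambda$, for monomials. The leaves $t=\mathrm{const}$ carry the symplectic form $\omega=\sum d\log x_{2i-1}\wedge d\log x_{2i}$ and the volume form $\Omega=\bigwedge d\log x_i$.

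The flow sends the leaf $t$ birationally onto the leaf $qt$, as we check at the end of sect. 3. Our equation is
$$x(qt)=\tau(x(t),t). \tag{2}$$
Up to birational equivalence it depends on $\Gamma$ only through $\Delta$, since minimal graphs with the same polygon are related by moves [GK].

The *resonance monomials* are

* the ratios $z_\alpha/z_\beta$ with $\alpha\ne\beta$ and $[\alpha]=[\beta]$;
* the products $\prod_{\alpha\in I}z_\alpha$ over proper non-empty sets $I$ with $\sum_I[\alpha]=0$.

On $X$ each of them has the form $ct^j$. We call $X$ **non-resonant** if, whenever $j=0$, no positive power of $c$ lies in $q^{\mathbb Z}$. This holds for all $(c_\alpha)$ outside countably many hypersurfaces, and often for all $(c_\alpha)$; see sect. 8.

## 3 Dimers and pairs of pants

### 3.1 The polytope of dimer configurations

Let $\mathcal P$ be the convex hull of the dimer configurations, regarded as 1-chains. It consists of the non-negative chains of total weight one at every vertex. We use the following description of its boundary, see [B] and [BGMS, sect. 2.2].

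*Over each corner of $\Delta$ there is one configuration. The configurations over a side are obtained from that of its initial corner by adding arbitrary subsets of the zig-zags parallel to this side. These zig-zags are disjoint.*

Fix a corner configuration $D_0$. The map $D\mapsto[D-D_0]$ projects $\mathcal P$ onto $\Delta$. Denote its fibres by $\mathcal P_m$. Every edge lies on a zig-zag, hence in a boundary configuration. So the barycentre of the boundary configurations is positive on all edges. It is therefore interior to $\mathcal P$, and $\mathcal P-D_0$ has full dimension in $H_1(\Gamma,\mathbb R)$.

For $v\in H^1(\Gamma,\mathbb R)$ the function $\varphi_v(m)=\max v(\mathcal P_m-D_0)$ is concave. If $v\in H^1(\tilde\Sigma,\mathbb R)$, then $v$ vanishes on $D-D_0$ for all boundary configurations $D$. Hence
$$\varphi_v\ge0,\quad\text{and if } v\ne0 \text{ then } \varphi_v(m)>0 \text{ at some interior lattice point.} \tag{3}$$

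**Lemma 1.** *If a difference $\gamma=D-D'$ of dimer configurations is a simple cycle bounding a disc in $\Sigma$, then $\gamma\ne0$ in $\Lambda$.*

*Proof.* Otherwise $\gamma$ separates $\tilde\Sigma$. The edges leaving the disc at black vertices of $\gamma$ lie on one side, and those leaving at white vertices lie on the other.

Let $O$ be the set of vertices outside the closed disc which lie on the first side. The configuration $D$ matches $O$ with itself. The edges joining $O$ to the rest of $\Gamma$ all start at white vertices of $O$. In any configuration the black vertices of $O$ use up its white vertices, so these edges are never occupied. Hence there are no such edges.

The same holds on the other side. An outer edge joining two vertices of $\gamma$ would connect the two sides, which is impossible. So no edge leaves the disc, and its complement is a face. This is absurd, since faces are discs. ∎

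### 3.2 Leading configurations

Call $v\in H^1(\Gamma,\mathbb R)$ *generic* if it does not vanish on any integral cycle which is non-zero in $\Lambda$. Such a $v$ may vanish on the zig-zags. From now on $m$ denotes an interior lattice point of $\Delta$, unless stated otherwise.

**Lemma 2.** *For generic $v$, the maximum of $v$ on $\mathcal P_m$ is attained at a single point, which is a dimer configuration $D_m(v)$. The classes $h_m(v)\in\Lambda$ of $D_m(v)-D_0$ form a basis of a primitive Lagrangian sublattice $L_v$.*

For the square lattice and generic weights, the triangulation used in the proof appears in [BB].

*Proof.* Perturb $v$ slightly to a class $v'$ which vanishes on no non-zero integral cycle. The faces of $\mathcal P$ on which $\varphi_{v'}$ is attained project isomorphically onto the cells of a subdivision of $\Delta$.

An edge of $\mathcal P$ corresponds to one alternating cycle. A two-dimensional face is either a parallelogram given by two disjoint cycles, or a triangle given by a theta graph [LP]. Disjoint cycles on a torus have proportional classes. So our subdivision is a triangulation.

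To a triangle with vertices $D_1,D_2,D_3$, listed counterclockwise, attach a pair of pants. Map it onto the theta graph so that its boundary circles go to $D_2-D_1$, $D_3-D_2$ and $D_1-D_3$. Glue the pants according to the triangulation. The remaining circles go to the zig-zags, each occurring once. Cap them with discs.

We obtain a closed oriented surface $S$ and a map $S\to\tilde\Sigma$ of degree $\pm1$. Such a map is surjective on $H_1$. The genus of $S$ is the number of interior vertices of the triangulation, so it is at most $g$. Therefore every $m$ is a vertex, carrying a configuration $D_m$, and $H_1(S)\simeq\Lambda$. The circles of a pants decomposition span a primitive Lagrangian sublattice. It is generated by the $g$ classes $h_m$, so they form its basis.

The $D_m$ also maximise $v$. Suppose $m$ were not a vertex of the graph of $\varphi_v$. Then $v$ would vanish on the difference between $D_m$ and a rational convex combination of the configurations at the other vertices of the triangulation. This difference is non-zero in $\Lambda\otimes\mathbb Q$, contrary to genericity.

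Thus the maximum set of $v$ on $\mathcal P_m$ is a face of $\mathcal P$. An edge of this face would be a contractible alternating cycle killed by $v$, which Lemma 1 excludes. ∎

We can now check that $\tau$ is defined on every leaf. The polytope $\mathcal P_m$ consists of the non-negative chains $D_m+\sum a_f\partial f$. It has full dimension in the variables $a_f$ modulo constants, and it is cut out by inequalities $a_f-a_{f'}\ge\text{integer}$. It therefore contains an alcove, so every $\partial f$ is a difference of two configurations. By Lemma 1, the variable of a quadrilateral face is non-constant on every leaf. Hence no spider move is singular along a whole leaf.

## 4 Integrability at roots of unity

In this section the ground field $k$ is algebraically closed, of characteristic zero or large in terms of $\Delta$, and $q\in k^\times$ has order $N$. Put $K=k(t)$ and assume that
$$\rho^{2N}\ne1\ \text{ in } K\ \text{ for every resonance monomial } \rho. \tag{4}$$

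### 4.1 The spectral curve

The algebra $\mathbb T_q$ is Azumaya of degree $N$ over $k[\lambda^{\pm N},\mu^{\pm N}]$. The reduced norm of $\mathfrak D$ is its determinant over $k[\lambda^{\pm1},\mu^{\pm N}]$. This is the dimer partition function of the cyclic $N$-fold cover $\Gamma_N$, with weight $q^{jm_1(e)}A_e$ on the $j$-th copy of $e$.

A configuration on $\Gamma_N$ projects to a point of $N\mathcal P$, and each vertex $ND$ has exactly one preimage. Dividing by the term of $ND_0$ we get
$$P=\sum_{m\in\Delta\cap\mathbb Z^2}\mathcal H_m\,U^{Nm}.$$
By the description in sect. 3.1, the restriction of $P$ to a side is a monomial times $\prod(1\pm z_\alpha^NU^{N[\alpha]})$. So the boundary coefficients lie in $K$.

The interior coefficients define a map $\pi:X_K\to\mathbb A^g_K$. Put $F=K(\mathcal H_m)$, and let $C$ be the closure of $\{P=0\}$ in the toric surface of $\Delta$.

A generic $v\in H^1(\tilde\Sigma,\mathbb R)$ orders the monomials $x^u$. Each non-zero rational function on $X$ then has a leading term $c(t)x^u$, and we call $u$ its *leading exponent*.

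**Lemma 3.**

1. *The leading term of $\mathcal H_m$ is a non-zero constant times $A(D_m(v)-D_0)^N$. Hence $\pi$ is dominant and separable, and the leading exponents of elements of $F$ lie in $NL_v$.*
2. *The $\mathcal H_m$ Poisson-commute.*
3. *For all values of the $\mathcal H_m$, the curve $C$ is geometrically integral and meets the toric boundary transversally at points $p_\alpha$. The generic curve is smooth.*

*Proof.* Part 1 follows from Lemma 2.

For part 2, the $\mathcal H_m$ are restrictions of Hamiltonians $\mathcal H'_m$ of the minimal graph $\Gamma_N$, which commute by [GK, Theorem 3.7]. The deck transformation, combined with a rescaling $\lambda\mapsto q^{\pm1}\lambda$, fixes our weights and preserves $\mathcal H'_m$. So at our weights $d\mathcal H'_m\in H_1(\Gamma_N,k)$ is deck-invariant. It therefore equals $1/N$ times the transfer of $d\mathcal H_m$. The transfer multiplies intersection numbers by $N$, and the claim follows.

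For part 3, the points $p_\alpha$ are distinct by (4). A proper factor of $P$ would select a set $I$ with $\sum_I[\alpha]=0$. Going round its Newton polygon gives $\prod_Iz_\alpha^N=\pm1$, contrary to (4). In characteristic zero the generic curve is smooth by Bertini's theorem, for any distinct $p_\alpha$. By constructibility the same holds in all large characteristics. ∎

### 4.2 The spectral sheaf

For each $\alpha$ choose $\beta\in\mathbb Z^2$ which completes $[\alpha]$ to a basis and points into $\Delta$. Then $U^{N\beta}$ is a local parameter at $p_\alpha$. The next lemma is proved in Appendix A, using the loop group presentation of [FM].

**Lemma 4.** *Let $A$ be a point of $X_K$ over any extension of $K$.*

1. *$M_A$ is a torsion-free sheaf of rank $N$ on $C\setminus\{p_\alpha\}$.*
2. *At $p_\alpha$ the lattices stable under $U^{\pm[\alpha]}$ and $U^\beta$ form a single chain with one-dimensional quotients, and $U^\beta$ shifts this chain by one step.*
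3. *A member of each chain can be chosen, compatibly with field extensions, so that the resulting sheaf $\mathcal E_A$ on $C$ has Euler characteristic $1$. On the top quotient of the chosen lattice $U^{[\alpha]}$ acts by $\varepsilon_\alpha/z_\alpha$, where $\varepsilon_\alpha\in\pm q^{\mathbb Z}$ is independent of $A$ and $t$.*
4. *The sheaf $\mathcal E_A$ with its $\mathbb T_q$-action determines $A$. The point $A$ is defined over any field of definition of $\mathcal E_A$.*

One step along a chain multiplies the eigenvalue of $U^{[\alpha]}$ by $q^{\pm1}$, with the same sign for all $\alpha$. Making $N$ steps is the same as twisting by $-p_\alpha$.

Let $J$ be the Jacobian of the generic curve, and let $F^s$ be the separable closure of $F$.

**Proposition 1.**

1. *The non-empty geometric fibres of $\pi$ are irreducible of dimension $g$. Over $F^s$ the generic fibre is birational to $J$.*
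2. *The map $\tau^N$ acts on it as the translation by a point $s\in J(F)$.*
3. *$J$ is simple over $F$. If $N$ is large in terms of $(n_\alpha)$, the multiples of $s$ are dense in $J$.*

*Proof.* (1) The Brauer group of a curve over an algebraically closed field vanishes [Gr]. So on the affine part of $C$ we have $\mathbb T_q=\mathrm{End}\,\mathcal V$ for a vector bundle $\mathcal V$. Extend $\mathcal V$ to $C$ by lattices with the eigenvalues of Lemma 4(3). Then $\mathcal E_A=\mathcal V\otimes\mathcal N_A$, where $\mathcal N_A$ is torsion-free of rank one and fixed degree.

Such sheaves form an irreducible variety of dimension $g$, since $C$ is integral with planar singularities [AIK]. By Lemma 4(4), the map $A\mapsto\mathcal N_A$ is injective over every field and preserves transcendence degree. Each component of the fibre has dimension at least $g$, so its generic point goes to the generic sheaf. Hence there is only one component, and it has dimension $g$.

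For the generic fibre take $\mathcal V=\mathcal E_{A_0}$, where $A_0$ is an $F^s$-point. Lemma 4(4) then gives birationality.

(2) Since $M_{\tau A}\simeq M_A$, the flow preserves the $\mathcal H_m$. At the generic point of $X$, the sheaf $\mathcal E_{\tau A}$ is obtained from $\mathcal E_A$ by some number $a_\alpha$ of steps in each chain. So $\tau^N$ is the translation by $s=-\sum a_\alpha p_\alpha$. Comparing eigenvalues gives $a\equiv\pm n\pmod N$. For large $N$ it follows that $a$ satisfies (1), as $n$ does.

(3) Let $g\ge2$. Consider triples $(y_1,y_2,\mathcal H)$, where $y_1,y_2$ are points of the torus lying on the curve $\mathcal H$ and imposing independent conditions on $\mathcal H$. These triples form an affine bundle over an open subset of a torus, so their Picard group is trivial.

The interior monomials cut out the canonical system of $C$. Hence $\mathrm{Pic}(C\times_FC)$ is generated by the fibres over the $p_\alpha$, the diagonal and, if it exists, the graph of the hyperelliptic involution. Thus $\mathrm{End}_FJ=\mathbb Z$ and $J$ is simple. For $g=1$ simplicity is automatic.

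It remains to see that $s$ is not torsion (for $q=1$ compare [GI]). Suppose a multiple of $\sum a_\alpha p_\alpha$ is the divisor of a function. All curves of the family are integral. After multiplication by an element of $F$, this function is therefore a unit on the universal affine curve, which is $\mathbb G_m^2\times\mathbb A^{g-1}$. So it is a monomial, and $a_\alpha$ is linear in $[\alpha]$, contrary to (1). ∎

From now on $N$ is large. Then the field of invariants of $\tau^N$ is $F$, and it is algebraically closed in $k(X)$.

Call a prime divisor of $X_K$ *horizontal* if it dominates $\mathbb A^g$, and *vertical* otherwise. The *width* of a divisor is the largest coordinate of a difference of two exponents in its equation.

**Lemma 5.** *For an irreducible polynomial $f$ over $K$, the zero set of $f(\mathcal H)$ in $X_K$ is a prime divisor of width at least $N$.*

*Proof.* By Proposition 1(1), $f(\mathcal H)=cx^uR^e$ with $c\in K$, $R$ irreducible and $e\ge0$. The vertices of its Newton polytope lie in $N\Lambda$. If $e=0$, or if $R$ has width less than $N$, then some prime $\ell$ divides $N$ and $e$, and hence also $u$. Then $f/c$ is an $\ell$-th power in $k(X)$, so it is one in $F$. This is absurd. ∎

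### 4.3 Regular tensors and the determinant map

After an étale base change, $X$ is birational to an abelian scheme with generic fibre $J$. We call a rational tensor field *regular on $J$* if it has no poles along this fibre.

A non-zero $\tau^N$-invariant tensor has neither zeros nor poles on $J$, because the orbits are dense. This applies to $\omega$, to $\Omega$ and to the Hamiltonian vector fields $\theta_m$ of the functions $\log\mathcal H_m$. In particular every horizontal divisor of $X$ is a divisor on $J$, since $\Omega$ would vanish along an exceptional one.

The $\theta_m$ form a translation-invariant frame of the vertical tangent bundle. The quotient bundle has a frame coming from the base. So the space of tensors of a given type regular on $J$ has a finite filtration, whose graded pieces have coefficients constant along $J$ in these frames. Translations by sections act trivially on the graded pieces, and the Lie derivatives $\mathcal L_{\theta_m}$ kill them. A unipotent operator of order prime to the characteristic is trivial. We conclude:

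$(*)$ *Every tensor regular on $J$ is invariant under $J[N]$ and is killed by a power of each $\mathcal L_{\theta_m}$.*

The same holds for a connection $\nabla$ along the leaves which is regular on $J$. To see this, apply $(*)$ to $\mathcal L_{\theta_m}\nabla$ and to the differences between $\nabla$ and its translates.

Let $X'$ be the space constructed with $q=1$ and Casimirs $\pm z_\alpha^N$. We choose the signs so that the boundary coefficients of $P$ are the same as for $X$. Lemmas 3 and 4 and Proposition 1(1) apply to $X'$. So the generic fibre of $X'$ is birational over $F$ to a component of $\mathrm{Pic}\,C$.

Twisting $\det\mathcal E_A$ by a suitable multiple of one point $p_\alpha$, we obtain a rational map
$$\Phi:X\dashrightarrow X'$$
preserving $t$ and the $\mathcal H_m$. Over $F^s$ it is multiplication by $N$ followed by a translation. By $(*)$, tensors and connections regular on $J$ descend to $X'$.

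**Lemma 6.** $\Phi^*\Omega'=c(t)\,\Omega$ *with* $c\ne0$.

*Proof.* Work over the algebraic closure of $K$. The form $\Omega$ descends to $\Omega_1=N^{-2g}\,\mathrm{Tr}_\Phi\Omega$.

Along any divisorial valuation $\Omega$ has at most a simple pole, and it has a pole only along toric valuations. The trace preserves regularity and simple poles. By (3), along each toric valuation some $\mathcal H_m$ has a pole. So no toric valuation lies over a divisor of the torus $X'$. Hence $\Omega_1/\Omega'$ is regular on a toric compactification of $X'$, and is constant. ∎

The leading exponent of a tensor is the largest leading exponent of its coefficients in the logarithmic frame $x_i\partial_{x_i},\ t\partial_t$. A connection along the leaves is written as $\nabla^0+S$, where $\nabla^0$ is trivial in this frame and $S$ is a tensor.

**Proposition 2.** *Let $u$ be the leading exponent of a tensor $\xi$ regular on $J$.*

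1. *$\langle u,h_m(v)\rangle=0$ in $k$ for all $m$.*
2. *If $u\in L_v$, then $u\in NL_v$.*

*The same holds for the leading exponent $u$ of $S$, if $\nabla^0+S$ is regular on $J$ and $v(u)>0$.*

*Proof.* By Lemma 3, $\theta_m$ is a constant vector field plus lower terms. So $\mathcal L_{\theta_m}$ multiplies the leading term of $\xi$ by $\pm N\langle u,h_m\rangle$. Part 1 now follows from $(*)$.

Let $\phi(u')$ be the leading exponent of $\Phi^*x'^{\,u'}$. Taking leading terms in Lemma 6 shows that $\det\phi\ne0$ in $k$. The logarithmic frames of $X$ and $X'$ thus differ by a matrix invertible over the valuation ring of $v$. Since $\xi$ descends to $X'$, we get $u\in\phi(\Lambda)$.

Put $v'=v\circ\phi$. Comparing the leading terms of the Hamiltonians gives $\phi(h_m(v'))=Nh_m(v)$. As $L_{v'}$ is primitive, $\phi(\Lambda)\cap L_v=NL_v$. This proves part 2.

For connections the argument is the same, since $\mathcal L_{\theta_m}\nabla^0$ and $\Phi^*\nabla^0-\nabla^0$ have no terms of positive weight. ∎

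## 5 Invariant tensors

We return to $\mathbb C$. In sects. 5–7, $q$ is not a root of unity and $X$ is non-resonant.

Any finite collection of data is defined over a finitely generated ring $R\subset\mathbb C$. By Appendix B there are homomorphisms $R\to\overline{\mathbb F}_p$ which satisfy (4) and do not kill a prescribed non-zero element. We call them *reductions*. We may thus take $p$ and $N$ as large as we like, and keep any finite number of non-vanishing conditions.

Call a tensor or a connection *constant* if its coefficients in the logarithmic frame lie in $\mathbb C(t)$.

**Proposition 3.**

1. *A rational tensor field $\xi$ with $\tau^*\xi=c(t)\xi$ is constant. So is an invariant rational connection along the leaves.*
2. *A finite extension of $\mathbb C(X)$ to which $\tau^*$ extends is unramified over $X$.*
3. *An invariant rational line in a tensor bundle is spanned by a constant tensor $\xi$ with $\tau^*\xi=c(t)\xi$.*

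*Proof.* (1) After reduction $\xi$ is regular on $J$, since its polar set there is invariant under $s$. So it has no horizontal poles. Its polar divisors have bounded width, so by Lemma 5 none of them is vertical. Thus $\xi$ is a Laurent polynomial in $x$.

Its leading exponents $u$, and the vectors $h_m(v)$, lie in finite sets independent of the reduction. For large $p$, Proposition 2(1) gives $\langle u,h_m\rangle=0$ in $\mathbb Z$. Hence $u\in L_v$, so $u\in NL_v$, and so $u=0$. This holds for every generic $v$. Therefore the Newton polytope of $\xi$ is $\{0\}$. For a connection the same argument gives $v(u)\le0$ for every generic $v$, with the same conclusion.

(2) After reduction, the branch divisor on $J$ is invariant under $s$, hence empty. Vertical branch divisors are excluded by their width. The branch divisors of the form $t=t_0$ make up a finite set invariant under $t\mapsto qt$, so there are none.

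(3) Let $\xi$ be a generator with coprime Laurent polynomial coefficients, and write $\tau^*\xi=\chi\xi$. After reduction, let $\psi$ be a non-zero coefficient of the first non-zero graded component of $\xi$, taken in the $\tau^N$-invariant frames of sect. 4.3.

Then $\xi/\psi$ is $\tau^N$-invariant, so it has no zeros or poles on $J$. Hence the divisor of $\psi$ is vertical. By Lemma 5, $\psi^e\in x^uF$ for some $e>0$ and $u\in\Lambda$.

The function $\chi\psi/\tau^*\psi$ is $\tau^N$-invariant, so it lies in $F$. Therefore
$$\chi^e\,x^u/\tau^*x^u\in F.$$
The zeros and poles of this function lie among those of $\chi$ and the $\tau^*x_i$, which have bounded width. By Lemma 5 it belongs to $k(t)$.

This conclusion is a linear relation among the monomial factors and the multiplicities of the prime factors of $\chi$ and the $\tau^*x_i$. These factors stay non-monomial and coprime under reduction, so the same relation holds over $\mathbb C$. Part 1 now applies to $x^{-u}\xi^{\otimes e}$. It shows that $\xi$ is a monomial times a constant tensor, and that this constant tensor has the required property. ∎

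## 6 The Galois pseudogroup

### 6.1 Poles of the flow

Let $j\in\mathbb Z$, and let $\Theta$ be a prime divisor of $X$ dominating the $t$-line. The linear form $u\mapsto\mathrm{ord}_\Theta\,\tau^{j*}x^u$ is an integral vector of $V$. Let $\mathcal R$ be the set of non-zero vectors obtained in this way. For $e\in V$ put $\nu_e=\omega(e,\cdot)\,e\in\mathfrak{sp}(V)$.

**Lemma 7.** *The set $\mathcal R$ spans $V$. No positive power of $\tau$ descends to a quotient of the torus $X_{\mathbb C(t)}$ of dimension between $1$ and $g$.*

*Proof.* Suppose $u$ annihilates $\mathcal R$. Then all $\tau^{j*}x^u$ are monomials. The flow acts monomially on the lattice of such $u$, so this property persists under reduction. All translates of the divisor of $x^u$ on $J$ by multiples of $s$ then avoid a fixed open set. Hence this divisor is empty and $x^u\in F$. So $u\in N\Lambda$, and $u=0$.

Suppose that $\tau^j$ descends to a quotient torus $T$. After reduction consider the map $J\dashrightarrow T$. The closure in $J\times J$ of the relation "lying in the same general fibre" is invariant under $(js,js)$, hence under the diagonal action of $J$. So the general fibres are cosets of a closed Galois-stable subgroup $B$.

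The coordinates of $T$ do not lie in $F$, so $B\ne J$. By simplicity $B$ is finite. If $\dim T\le g$, the map $J/B\dashrightarrow T$ is dominant and generically injective. This makes the abelian variety $J/B$ unirational, which is absurd. ∎

**Lemma 8.** *A constant tensor along the leaves with $\tau^*\xi=c(t)\xi$ is killed by $\nu_e$ for all $e\in\mathcal R$. There is no invariant constant torsion-free connection along the leaves.*

*Proof.* Let $e$ come from $(j,\Theta)$. Choose a symplectic basis in which $e=(a,0,\dots,0)$, and put $y_i=\tau^{j*}x_i$. Work on a general leaf, near a general point of $\Theta$.

The form $\omega=\sum d\log y_{2i-1}\wedge d\log y_{2i}$ has zero residue along $\Theta$. So $y_2$ is constant on $\Theta$. Let $\eta=\log y_2-\mathrm{const}$ vanish on $\Theta$. Since $\Omega$ does not vanish, $\eta$ vanishes to order one. It follows that
$$w=\log y_1-a\log\eta,\quad \eta,\quad \log y_3,\ \dots,\ \log y_{2g}$$
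are local coordinates.

In these coordinates $\partial/\partial\log y_1=\partial_w$ and $\partial/\partial\log y_2=\partial_\eta-(a/\eta)\partial_w$. The tensor $\tau^{j*}\xi$ therefore has components $\exp(\pm\nu_e/a\eta)\,\xi(q^jt)$. It is regular along $\Theta$, so $\nu_e\xi=0$.

For a connection, $Q_i=\nabla d\log y_i$ are constant quadratic forms in the $d\log y_l$. Regularity of $Q_2=\nabla d\eta$ implies that it does not involve $d\log y_1$. Now consider the regular tensor
$$\nabla dw=Q_1-\frac a\eta\,Q_2+\frac a{\eta^2}\,d\eta^2 .$$
Its coefficient of $dw\,d\eta$ shows that $Q_1$ does not contain $(d\log y_1)^2$. Then nothing cancels the double pole. Since $\mathcal R\neq\emptyset$, no such connection exists. ∎

### 6.2 Continuous symmetries

**Lemma 9.** *There is no invariant rational vector field $\zeta$ on $X$ with $\zeta t=t$.*

*Proof.* By Proposition 3, $\zeta$ is constant. So $\gamma\mapsto\zeta\log A(\gamma)$ is a class $\zeta\in H^1(\Gamma,\mathbb C(t))$, and $\zeta(\alpha)=n_\alpha$.

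After reduction, $\zeta\mathcal H_m$ is a Laurent polynomial lying in $F$. By Lemma 5 it is a polynomial in the $\mathcal H$'s. Let $\kappa_m(t)$ be its coefficient of $\mathcal H_m$. Distinct monomials in the $\mathcal H$'s have distinct leading exponents. Hence
$$N\zeta(D_m(v)-D_0)=\kappa_m \tag{5}$$
for every generic $v\in H^1(\tilde\Sigma,\mathbb R)$. Thus $\zeta$ kills all differences $D_m(v)-D_m(v')$. This is true in every reduction, so it is true over $\mathbb C$.

These differences span $\Lambda\otimes\mathbb Q$. Indeed, a class $v_0\in H^1(\tilde\Sigma,\mathbb R)$ killing them satisfies $\varphi_{v_0}(m)=-\varphi_{-v_0}(m)$, so it vanishes by (3). Together with $\zeta(\alpha)=n_\alpha$, this gives $\zeta\in H^1(\Gamma,\mathbb Q)$. So $\kappa_m$ does not depend on $t$.

We can now compare leading terms for the generic weights $v+\epsilon\zeta$, which grade $t$ as well. Lemma 2 covers these weights, so (5) holds for them too. Letting $\epsilon\to\pm\infty$, we find that the maximum and the minimum of $\zeta$ on $\mathcal P_m$ coincide. So $\zeta$ kills all faces and comes from $H^1(\Sigma)$. This contradicts (1). ∎

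### 6.3 The main theorem

A *Darboux frame of order $r$* is the $r$-jet of a local Poisson isomorphism $(V\times\mathbb C,0)\to X$ under which $t$ becomes $t_0e^\epsilon$, where $\epsilon$ is the coordinate on $\mathbb C$. These frames form a principal bundle $X_r\to X$ under a connected group $\mathsf G_r$.

**Theorem 1.** *Let $\Delta$ have an interior lattice point and let $\tau$ have infinite order. Suppose that $q$ is not a root of unity and $X$ is non-resonant. Then for every $r$ the flow has only constant rational invariants on $X_r$. Equivalently, its Galois pseudogroup consists of all local transformations of $X$ preserving the Poisson bracket and $dt/t$.*

*Proof.* By Proposition 3(1), the invariants of $\tau$ in $\mathbb C(X)$ are constants. The action on $X_r$ is a linear difference equation over $\mathbb C(X)$. By Picard–Vessiot theory [PS, ch. 1], $X_r$ has an invariant rational reduction to the Galois group $G\subset\mathsf G_r$ of this equation. It suffices to show that $G=\mathsf G_r$ for $r\ge2$.

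First we show that $G\to Sp(V)$ is onto. Otherwise Chevalley's theorem gives an invariant line, in a sum of tensor bundles along the leaves, whose stabiliser $\mathfrak g\subset\mathfrak{sp}(V)$ is proper. By Proposition 3(3) and Lemma 8, this line is constant and $\mathfrak g$ contains all $\nu_e$, $e\in\mathcal R$.

Split $\mathcal R$ into classes connected by non-orthogonality. By Lemma 7 their spans give an orthogonal decomposition $V=\bigoplus V_i$. Identify $\mathfrak{sp}(V)$ with $S^2V$. The bracket of $e^2$ and $e'^2$ is a non-zero multiple of $\omega(e,e')\,ee'$. Hence the $\nu_e$ generate $\bigoplus\mathfrak{sp}(V_i)$.

The remaining summands $V_i\otimes V_j$ of $\mathfrak{sp}(V)$ are pairwise non-isomorphic irreducible modules over this subalgebra. So, after merging some of the $V_i$, we have $\mathfrak g=\bigoplus\mathfrak{sp}(V_i)$ with at least two summands. The differential of $\tau$ permutes these rational subspaces. A power of $\tau$ therefore descends to the quotient torus corresponding to the smallest one. This contradicts Lemma 7.

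The Lie algebra of $\mathsf G_r$ consists of the Hamiltonians $\epsilon^jS^iV^*$ with $i\ge1$ and $2\le i+j\le r+1$. Its nilradical is generated by the two non-isomorphic irreducible $Sp(V)$-modules $\epsilon V^*$ and $S^3V^*$. If $G\neq\mathsf G_r$, then its image in $Sp(V)\ltimes V$ or in $Sp(V)\ltimes S^3V$ is a Levi subgroup.

In the first case we get an invariant vector field with $\zeta t=t$, contrary to Lemma 9. In the second we get an invariant torsion-free connection along the leaves, contrary to Proposition 3(1) and Lemma 8. ∎

The condition on $q$ is necessary, since at a root of unity $t^N$ and the $\mathcal H_m$ are invariants.

## 7 Irreducibility and algebraic independence

Let $\mathbb U\supset\mathbb C(t)$ be an algebraically closed field with a $\mathbb C$-linear automorphism $\sigma$ such that $\sigma t=qt$. A *difference field* is a subfield $L\supset\mathbb C(t)$ with $\sigma L=L$. A *solution* of (2) is a point $x$ over $\mathbb U$ with $\sigma x=\tau(x,t)$.

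Statements about derivatives refer to any derivation of $\mathbb U$ which extends $t\,d/dt$ and commutes with $\sigma$. They apply, for example, to meromorphic solutions.

For a $\mathsf G_r$-variety $Q$, let $Q_X$ be the associated bundle over $X$. The flow acts on it, so we can speak of solutions in $Q_X$.

**Lemma 10.** *Let $x$ be a generic solution which is not algebraic over a difference field $L$. Let $Q$ be homogeneous, and let $y$ be a solution in $Q_X$ lying over $x$. Then $\mathrm{tr.deg}_L\,L(y)=2g+\dim Q$.*

*Proof.* We may take $L$ algebraically closed. Let $Z\subset Q_X\otimes_{\mathbb C[t^{\pm1}]}L$ be the locus of $y$ over $L$, and suppose that it is a proper subvariety. It is defined over a finitely generated field $L_0$, and $\sigma Z=\tau Z$.

The $j$-jet of $Z$ at $y$ is therefore a solution in another associated bundle. Its transcendence degree over $\mathbb C(t,x)$ is at most that of $L_0(y)$, for all $j$. Since the Galois group is full, invariant subvarieties of associated bundles come from subvarieties stable under the structure group [PS, ch. 1]. So the orbits of these jets have bounded dimension.

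For a formal Hamiltonian $f$ at $x$, let $\mathcal Df$ be the normal component along $Z$ of its prolonged vector field. This is a linear differential operator, and by homogeneity $\mathcal Df\neq0$ for some $f$. Choose a Darboux coordinate $\ell$ which vanishes at $x$ and is non-constant on $Z$. Then $\ell^{-i}\mathcal D(\ell^if)$ is a non-zero polynomial in $i$.

So for large $i$ the sections $\mathcal D(\ell^if)$ are non-zero, and their orders of vanishing at $y$ tend to infinity. The orbit dimensions are thus unbounded, a contradiction. ∎

**Theorem 2.** *Under the hypotheses of Theorem 1, let $x$ be a generic solution.*

1. *For any difference field $L$, either $x$ is algebraic over $L$, or its coordinates and all their derivatives are algebraically independent over $L$.*
2. *Let $\mathbb C(t)=L_0\subset\dots\subset L_r$ be difference fields. Suppose that each step either has transcendence degree less than $2g$, or is generated by a solution of $\sigma y=a\cdot y$. Here $a$ is a point, over the preceding field, of a connected complex algebraic group acting on a variety. Then $x$ is not algebraic over $L_r$.*
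3. *Let $x^{(1)},\dots,x^{(r)}$ be generic solutions of such equations, with the same $q$. If they are pairwise algebraically independent over $\mathbb C(t)$, then all their coordinates and derivatives are algebraically independent. If two of them are dependent, they have the same $g$, and each is a rational function of roots of $t$ and of the coordinates of the other.*

The relation in part 3 is what we mean by a Bäcklund transformation.

*Proof.* (1) Apply Lemma 10 to the bundle of jets of sections of the projection $t:X\to\mathbb C^\times$. Its fibre is homogeneous.

(2) By part 1, a step of transcendence degree less than $2g$ cannot make $x$ algebraic. For a step of the second kind, enlarge $\mathbb U$ by an independent generic point $\Psi$ of the group, with $\sigma\Psi=a\Psi$. Adjoining $\Psi$ does not make $x$ algebraic. The coordinates of $\Psi^{-1}y$ are fixed by $\sigma$. So they can be adjoined one at a time, by steps of transcendence degree at most $1<2g$.

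(3) Suppose that $x^{(1)},\dots,x^{(r)}$ is a minimal dependent family and $r\ge3$. By part 1, each member is algebraic over the others. So the Jacobian matrices $B_i=\partial x^{(r)}/\partial x^{(i)}$ are invertible, and they intertwine the linearised equations.

Adjoin an independent generic solution $\eta$ of the equation linearised at $x^{(2)}$. Put $L=\mathbb C(t,x^{(2)},\dots,x^{(r-1)},\eta)$. Then $x^{(1)}$ is not algebraic over $L$. But $B_1^{-1}B_2\eta$ is a non-zero solution of the equation linearised at $x^{(1)}$, and it is algebraic over $L(x^{(1)})$. This contradicts Lemma 10 for $Q=V\setminus0$.

Hence pairwise independent solutions are independent. Their successive derivatives satisfy inhomogeneous linear difference equations. By the argument of part 2, $x^{(i)}$ does not become algebraic when the derivatives of the other solutions are adjoined. Part 1 then gives the independence of all derivatives.

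Finally, two dependent solutions are algebraic over each other by part 1. They generate a finite $\sigma$-stable extension of each function field. By Proposition 3(2) it is an unramified covering of each torus, so it is generated by roots of monomials. ∎

## 8 Examples

Passing to a power of the flow or to a finite covering does not affect the conclusions above. We therefore write the examples in face variables.

### 8.1 Polygons with four boundary points

Here no two zig-zags have the same class. A proper set $I$ with $\sum_I[\alpha]=0$ exists only for a parallelogram, where it is a pair of opposite sides. For such a pair $\sum_In_\alpha\ne0$, by (1). So no resonance monomial is constant, and Theorems 1 and 2 hold for every $q$ which is not a root of unity, with no further condition.

More generally, let all sides of $\Delta$ be primitive. Then all values of the Casimirs are non-resonant, provided $(n_\alpha)$ avoids finitely many hyperplanes.

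### 8.2 The relativistic Toda chain

The polygon of the $n$-particle chain has four boundary points and $g=n-1$. The equation reads
$$y_i(qt)\,y_i(t/q)=\frac{(1+y_{i-1})(1+y_{i+1})}{(1+y_i^{-1})^2},\qquad i\in\mathbb Z/n,\qquad \prod_iy_i=t .$$
It is irreducible for every $n\ge2$. For $n=2$ it is the $q$-Painlevé equation of type $A_7^{(1)\prime}$, whose irreducibility is due to S. Nishioka [N2]. Its solution $y_1=y_2=\sqrt t$ shows that the word "generic" cannot be dropped from Theorem 2.

The theorems cover equally the other Toda systems $Y^{N,k}$ with $k<N$ considered in [BGM2].

### 8.3 The pentagram map

By [FM, sect. 8.5], the pentagram map on twisted $l$-gons is
$$u_i\mapsto v_{i-1}^{-1},\qquad v_i\mapsto u_{i+2}\,\frac{(1+v_i)(1+v_{i+3})}{(1+v_{i+1}^{-1})(1+v_{i+2}^{-1})},\qquad i\in\mathbb Z/l .$$
Its polygon is the parallelogram spanned by $(1,0)$ and $(2,l)$. On the level $\prod u_iv_i=1$ the map is integrable.

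Consider instead the level $\prod u_iv_i=q$, where $q$ is not a root of unity. For odd $l\ge3$ the polygon has four boundary points, and we obtain an irreducible equation of order $2l-2$. For even $l\ge4$ the order is $2l-4$, and the only resonance conditions concern the two ratios of parallel zig-zags.

## Appendix

### A. Flags and the spectral sheaf

We prove Lemma 4. Let $K'$ be the field over which $A$ is defined.

Choose the basis of $\mathbb Z^2$ so that no zig-zag is parallel to the $\lambda$-direction, and cut $\Sigma$ along this direction. Following [FM, sect. 6], divide the zig-zags into those going right and those going left. Draw each family by straight lines in general position. This gives reduced words for two affine permutations $w,\bar w$ of period $d$, the width of $\Delta$. We take for $\Gamma$ the minimal graph of the concatenated word.

Eliminating the black vertices one after another gives a basis $e_i$, $i\in\mathbb Z$, of $M_A$ with $\lambda e_i=e_{i+d}$. In this basis $\mu$ is the product of the elementary matrices of the two words and a shifted diagonal matrix. The space $Y$ consists of the parameters of this product, modulo periodic rescalings of the $e_i$.

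So $M_A$ is free of rank $dN$ over $K'[\lambda^{\pm N}]$. It is killed by the reduced norm $P$, and $C$ has degree $d$ over the $\lambda^N$-line. This proves part 1.

In the completion of $M_A$ at $\lambda=0$ consider the flag $\mathcal F_j=\prod_{i\ge j}K'e_i$. The relative position of $\mathcal F$ and $\mu^{-1}\mathcal F$ is one of the two permutations, say $w$. Straight lines cross at most once, so the length of $w^r$ is $|r|$ times that of $w$. Hence the flags $\mu^{-r}\mathcal F$ lie on an infinite minimal gallery, and therefore in one apartment [AB, Theorem 5.73 and sect. 11.8]. This means that there is a topological basis $f_i$, with $\lambda f_i=f_{i+d}$, such that
$$\mu^{-r}\mathcal F_j=\prod_{w^r(i)\ge j}K'f_i\qquad\text{for all }r,j\in\mathbb Z .$$

Consequently $\mu f_i$ involves only those $f_j$ for which $w^r(j)\ge w^{r}(w(i))$ for all $r$. Lines of different slopes cross. So such a $j$ has the same slope as $i$, and $j\ge w(i)$. The module and the flag therefore split according to slopes. On each summand the corresponding monomial $U^{[\alpha]}$ is triangular.

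The matrix $\left(\begin{smallmatrix}1&0\\a&1\end{smallmatrix}\right)$ lies in the unipotent double coset of $\left(\begin{smallmatrix}0&-1/a\\a&0\end{smallmatrix}\right)$. Multiplying along a wire, we find that the diagonal entries of $U^{[\alpha]}$ on the wires of $\alpha$ are $\pm q^j/z_\alpha$.

By (4), the central element $(U^{[\alpha]})^N$ has different diagonal entries on different parallel zig-zags. Hensel's lemma now splits the module and the flag into summands $M_\alpha$. These are the completions of $M_A$ at the punctures $p_\alpha$.

The monomial $U^\beta$ shifts the induced flag of $M_\alpha$ by one step. So $M_\alpha$ is one-dimensional over $K'((U^\beta))$, and its stable lattices are exactly the members of this flag. The same argument applies at $\lambda=\infty$ to the flag $\bar{\mathcal F}_j=\prod_{i\le j}K'e_i$. This proves part 2.

Define $\mathcal E_A$ by the lattices $\mathcal F_0$ and $\bar{\mathcal F}_0$. Its cohomology is the line $K'e_0$ in degree zero. This proves part 3.

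From $\mathcal E_A$ we recover all $\mathcal F_j$ and $\bar{\mathcal F}_j$, by moving along the chains in the order prescribed by the wires. We then recover the lines $K'e_j=M_A\cap\mathcal F_j\cap\bar{\mathcal F}_j$, and hence the matrix of $\mu$ up to rescaling. The parameters of a factorisation along a reduced word are read off successively from the unique minimal gallery of that type. All these steps are rational over any field of definition of $\mathcal E_A$. This proves part 4.

### B. Choice of the primes

Let $R\subset\mathbb C$ be a finitely generated ring with fraction field $E$. Let $\rho_1,\dots,\rho_r\in R^\times$ be the values of the constant resonance monomials. The non-constant ones satisfy (4) automatically.

The group $E^\times$ is the product of a finite group and a free abelian group. By non-resonance, for a large prime $\ell>\max(r,2)$ each pair $q,\rho_j$ is independent modulo $\ell$-th powers. This remains true in $E'=E(\sqrt[\ell]{1})$.

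A vector space over $\mathbb F_\ell$ is not a union of $r$ hyperplanes. By Kummer theory there is therefore a Galois automorphism over $E'$ which fixes $q^{1/\ell}$ and moves every $\rho_j^{1/\ell}$. By Chebotarev's theorem for arithmetic schemes [S], it occurs as the Frobenius at a Zariski dense set of closed points.

In their residue fields $q$ is an $\ell$-th power and no $\rho_j$ is. Hence $\rho_j^2$ is not a power of $q$ there, that is, $\rho_j^{2N}\ne1$.
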